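# Exact Single Source Fault Tolerant Distance Oracle in Nearly Optimal Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an undirected unweighted graph with $n$ vertices and a source $s$, and let $f$ be any constant. We construct a deterministic oracle that takes a vertex $t$ and at most $f$ faulty edges, and returns the *exact* distance from $s$ to $t$ in the surviving graph. It has size $\tilde O(n^{2-1/(f+1)})$ and query time $\tilde O(1)$. For $\sigma$ sources the size is $\tilde O(\sigma^{1/(f+1)}n^{2-1/(f+1)})$. For every $f$ and $\sigma$, this size is optimal up to polylogarithmic factors, even among oracles with unbounded query time.

Until now, an exact oracle with subquadratic space and fast queries was known only for one fault. For two faults, Das and Gupta recently obtained subquadratic space by allowing a $(1+\varepsilon)$-approximation. They left three faults open, even with approximation.

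## 1 Introduction

One breadth-first search gives a table of size $O(n)$ with all distances from a source. When a few links fail, the table goes out of date, and we would like to avoid searching the graph again. So we preprocess the graph into a *fault tolerant distance oracle*, which supports the following operation.

> Query$(s,t,F)$: return the distance from $s$ to $t$ in $G-F$, where $F$ has at most $f$ edges.

Following Das and Gupta [DasG26], we write Sdo$(f)$ for such an oracle with one fixed source, and Do$(f)$ if every vertex is a source.

For undirected graphs, the all-pairs problem is well understood. Exact oracles with $\tilde O(n^2)$ space and $\tilde O(1)$ query time were found for one fault [DTCR08], then for two [DP09], and then for any constant number [DeyG24]. With a single source one hopes for much less space. With arbitrary weights this is impossible, since two faults already force quadratic space for exact answers [BGPV17]. So we consider unweighted graphs.

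Here the answer was known only for one fault. Gupta and Singh [GS18] gave an exact Sdo$(1)$ with $\tilde O(n^{3/2})$ space and $\tilde O(1)$ query time. For $f\ge2$, one could use a quadratic all-pairs oracle, or store a sparse subgraph [Par15, BGPV17] and search it at every query. Das and Gupta [DasG26] identify a subquadratic Sdo$(f)$ for $f\ge 2$ as a central question of the area. They give a $(1+\varepsilon)$-approximate Sdo$(2)$ and explain why their method stops before three faults.

| Oracle | Space | Query | Approx. | Graph | Ref. |
|---|---|---|---|---|---|
| Sdo$(1)$ | $\tilde O(n^{3/2})$ | $\tilde O(1)$ | exact | unweighted | [GS18] |
| Sdo$(2)$ | $O(n^{5/3})$ | $O(n^{5/3})$ | exact | unweighted | [Par15] |
| Sdo$(f)$ | $\tilde O(n^{2-1/2^f})$ | $\tilde O(n^{2-1/2^f})$ | exact | unweighted | [BGPV17] |
| Do$(f)$ | $\tilde O(n^2)$ | $\tilde O(1)$ | exact | weighted | [DeyG24] |
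| Sdo$(2)$ | $\tilde O(n^{3/2})$ | $\tilde O(1)$ | $1+\varepsilon$ | weighted | [DasG26] |
| Sdo$(f)$ | $\tilde O(n^{2-1/(f+1)})$ | $\tilde O(1)$ | exact | unweighted | **Theorem 1.1** |

*Table 1: Edge faults in undirected graphs, for constant $f$ and $\varepsilon$ and polynomially bounded integer weights.*

### 1.1 Our Result

**Theorem 1.1.** Fix $f\ge1$. Let $G$ be an undirected unweighted graph with $n$ vertices, and let $S$ be a set of $\sigma\ge1$ sources. There is a deterministic oracle of size
$$\tilde O\big(\sigma^{1/(f+1)}\,n^{2-1/(f+1)}\big)$$
that answers Query$(s,t,F)$ exactly in $\tilde O(1)$ time, for all $s\in S$, all vertices $t$, and all sets $F$ of at most $f$ edges.

The hidden factors are $\log^{O(f^2)}n$ in the size and $\log^{O(f^3)}n$ in the query time. Preprocessing takes $n^{O(f)}$ time. For one source, the size is $\tilde O(n^{5/3})$ for two faults and $\tilde O(n^{7/4})$ for three.

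The matching lower bound follows from Parter's construction for subgraphs [Par15]. We include the proof in Appendix B.

**Theorem 1.2.** Any such oracle, whatever its query time, needs $\Omega(\sigma^{1/(f+1)}n^{2-1/(f+1)})$ bits on some graph.

On the way we get a bound in terms of the diameter. It gives an exact Sdo$(f)$ of nearly linear size when the diameter is polylogarithmic.

**Theorem 1.3.** In the setting of Theorem 1.1, there is also an exact oracle with size $\tilde O(\sigma n\cdot\mathrm{diam}(G))$ and query time $\tilde O(1)$.

### 1.2 Related Work

For one fault and $\sigma$ sources, Bilò et al. [BCG+18] obtained size $\tilde O(\sigma^{1/2}n^{3/2})$ with query time $O(\sqrt{\sigma n})$, and [GS18] reduced the query time to $\tilde O(1)$. Subgraphs that preserve distances from the sources were studied in [PP13, Par15, GK17, BGPV17]. Among approximate oracles for many faults, we mention the single source oracle with stretch $2f+1$ of [BGLP16], the subquadratic near-additive oracle with polynomial query time of [BCC+24], and the constant-stretch oracle of [HLRS26].

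We use several ideas from earlier work.

- Duan and Ren [DR22] introduced the idea of storing a fault set that maximizes a distance under constraints, and using it to hit the unknown path. Dey and Gupta [DeyG24] constrain such maximizers by their distance from an endpoint, as we also do.
- Netpoints are due to Chechik, Cohen, Fiat and Kaplan [CCFK17].
- Sampled vertices serve as extra sources in [BGPV17, GS18].
- The parity argument in Lemma 5.2 is modelled on the restoration lemma of Afek et al. [ABK+02].
- Lemma 5.3 is close in spirit to vertex sparsifiers for small cuts [CDK+21]. The uncrossing step in its proof appears in [LM13].

## 2 Preliminaries

We assume that $G=(V,E)$ is simple and connected, since components can be treated separately. Constants may depend on $f$, and $\tilde O$ hides a factor $\log^c n$ where $c$ depends only on $f$. Space is counted in words of $O(\log n)$ bits.

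A *fault set* is a set of at most $f$ edges. The endpoints $V(F)$ of a fault set $F$ are its *affected* vertices. We write $d_F$ for distances in $G-F$, and $d=d_\emptyset$. For $U\subseteq V$, let $d_F(a,U)=\min_{u\in U}d_F(a,u)$. Put
$$\mu_F(u)=d(u,V(F)),$$
which is $\infty$ if $F$ is empty. For a path $P$, let $|P|$ be its length and $P[a,b]$ its subpath from $a$ to $b$.

To break ties, give the $i$-th edge weight $1+2^{-i}$. This selects one shortest $a$–$b$ path $\pi_F(a,b)$ in $G-F$. We call these paths *canonical*. Their subpaths are canonical too. Let $\pi=\pi_\emptyset$, and let $T_u$ be the tree formed by the paths $\pi(u,\cdot)$. Lengths always count edges.

**Lemma 2.1.**
(a) If $d(a,b)\le\mu_F(a)$, then every shortest $a$–$b$ path of $G$ avoids $F$.
(b) If $F\neq\emptyset$ and $d_F(o,u)<\infty$, then $|d_F(o,u)-d_F(o,y)|\le\mu_F(u)$ for some affected vertex $y$.

*Proof.* In (a), every edge of the path has an endpoint at distance less than $\mu_F(a)$ from $a$. For (b), let $y$ be an affected vertex closest to $u$ in $G$. By (a), $d_F(u,y)=\mu_F(u)$, and the triangle inequality finishes the proof. ∎

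**Definition 2.2 (Clear pair).** A pair $(u,b)$ is *clear* for $F$ if $ub$ is an edge outside $F$, or if $d(u,b)\le\max\{\mu_F(u),\mu_F(b)\}$.

For a clear pair, $\pi(u,b)$ avoids $F$, so $\pi_F(u,b)=\pi(u,b)$.

**Lemma 2.3 (Regions).** For every $u$ and $\tau\ge1$ there is a family $\mathcal Z(u,\tau)$ of $O(\log^{2f}n)$ subtrees of $T_u$, rooted at $u$, with the following property. If $(u,b)$ is clear for $F$ and $d(u,b)=\tau$, then some $Z\in\mathcal Z(u,\tau)$ contains $\pi(u,b)$ and no edge of $F$.

*Proof.* A *test* prescribes one bit in the name of a vertex's ancestor at depth $2^k$, for some $2^k\le\tau$. There are $O(\log^2n)$ tests. For each set of at most $f$ tests, form the union of the paths $\pi(u,x)$ over all vertices $x$ of depth $\tau$ that pass them. These unions are the family.

Consider an edge of $F$ in $T_u$ whose lower endpoint $y$ has depth $i\le\tau$. Its existence implies $\mu_F(u)<\tau$. Let $2^k\le i<2^{k+1}$, and let $y'$ be the ancestor of $y$ at depth $2^k$. We claim that $y'\notin\pi(u,b)$.

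If $ub$ is an edge outside $F$, then $y'=y\ne b$. Otherwise $\mu_F(b)\ge\tau$, whereas $y'\in\pi(u,b)$ would give $d(b,y)\le(\tau-2^k)+(i-2^k)<\tau$.

So some test is passed by $b$ and failed by every descendant of $y'$. Choose one such test for each of these edges. ∎

**Lemma 2.4 (Levels).** There are integer *levels* $\rho(v)\ge0$ with $\sum_v\rho(v)=O(n\log^2n)$ such that every canonical path with $k\ge1$ edges has a vertex of level at least $4k$.

*Proof.* There are $n^{O(f)}$ canonical paths. So for each $i$, the greedy algorithm finds a set $A_i$ of $O(2^{-i}n\log n)$ vertices that hits all canonical paths with $2^i$ edges. Let $\rho(v)$ be the largest $2^{i+3}$ with $v\in A_i$, or $0$ if there is none. ∎

We use three published results, each with a deterministic polynomial-time construction.

1. **Static distances [TZ05].** There is an oracle of size $\tilde O(n)$ that estimates distances in $G$ in $\tilde O(1)$ time with stretch $\gamma=O(\log n)$. It gives an estimate $\hat\mu_F(u)$ with $\mu_F(u)\le\hat\mu_F(u)\le\gamma\mu_F(u)$.
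2. **Sparse covers [AP90].** For every $r\ge1$ there is a family of vertex sets, called *clusters*, such that every ball of radius $r$ lies in a cluster. Every cluster induces a connected subgraph of radius $O(r\log n)$, and every vertex lies in $O(\log n)$ clusters.
3. **Reachability [BCR16].** Every digraph with a source has a subgraph with in-degrees at most $2^f$ that preserves reachability from the source after the deletion of any set of at most $f$ arcs.

**Lemma 2.5.** Fix $U\subseteq V$. For every vertex $u$ and fault set $D$ there is a set $B(u,D)\subseteq U$ of at most $2^f$ vertices with the following property, for every fault set $F$. If some path is a shortest $u$–$U$ path both in $G-D$ and in $G-F$, then $B(u,D)$ contains a vertex of $U$ nearest to $u$ in $G-F$.

*Proof.* In $G-D$, keep the edges between consecutive BFS layers from $u$ and direct them away from $u$. Add a sink, with arcs from the vertices of $U$ at distance $d_D(u,U)$. Let $B(u,D)$ be the in-neighbours of the sink in the subgraph of [BCR16]. The assumed path shows that the sink is reachable after deleting $F$. Hence some $b\in B(u,D)$ has $d_F(u,b)\le d_D(u,U)=d_F(u,U)$. ∎

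## 3 Overview

We reduce the problem to building the following structure.

**Definition 3.1 (Finder).** A *finder* for a nonempty set $U\subseteq V$ takes $s\in S$ and a fault set $F$, and outputs a list of vertices of $U$ in $\tilde O(1)$ time. If $d_F(s,U)<\infty$, the list must contain a vertex of $U$ nearest to $s$ in $G-F$. Every vertex that the finder can output is stored in it explicitly.

**A constant number of steps.** By Lemma 2.1(b), a shortest path of $G-F$ can come close to the faults only around $2f$ positions. We show that it can therefore be traversed in $O(f)$ steps between clear pairs, while an average vertex needs only $\tilde O(1)$ different step lengths. A finder gives $\tilde O(1)$ candidates for the end of each step, and we can afford to follow them all. So $\tilde O(n)$ finders give an exact oracle.

**Windows.** Suppose that the path we want from $u$ to $U$ avoids a known fault set $D$, and is less than $\Delta$ longer than a shortest path in $G-D$. We find its end using $\tilde O(\Delta)$ space. Each subproblem creates up to $\tilde O(\Delta)$ new ones, so a direct recursion would cost $\Delta^{\Theta(f)}$. We arrange the subproblems by the binary expansions of the path lengths, so that their own values of $\Delta$ *sum* to $\tilde O(\Delta)$.

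**A gap between scales.** Let $L\approx(n/\sigma)^{1/(f+1)}$, and ignore logarithms. We show that $f$ faults cannot disturb all of the $f+1$ scales $g=1,L,\dots,L^f$. At one of these scales, each distance of $G-F$ that is at most $Lg$ exceeds the original distance by less than $g$.

At that scale we walk through a fixed set of about $\sigma+n/(Lg)$ vertices until the remaining distance is confined to a window of width $O(g)$. A finder then has size about
$$\Big(\sigma+\frac n{Lg}\Big)g\le\sigma L^f+\frac nL=O\big(\sigma^{1/(f+1)}n^{f/(f+1)}\big).$$

Section 4 develops the first two ideas, which already prove Theorem 1.3. Sections 5–7 add the third.

## 4 Warm-up: Graphs of Small Diameter

### 4.1 Walking along an unknown shortest path

We use one search procedure three times, so we describe it abstractly. Fix an origin $o$, a target set $U$ and a fault set $F$ with $d_F(o,U)<\infty$.

A vertex $w$ is *ahead of* $u$ if $d_F(u,w)+d_F(w,U)=d_F(u,U)<\infty$. This relation is transitive, and distances add along it. The *position* of $u$ is $p(u)=d_F(o,u)$. The *marks* are the number $d_F(o,U)$ and the finite positions of the affected vertices. There are at most $2f+1$ marks. By Lemma 2.1(b),
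$$\mu_F(u)\ \ge\ \text{the distance from }p(u)\text{ to the nearest mark.}\tag{1}$$

Let $u$ be ahead of $o$. An integer $\tau$ with $1\le\tau\le d_F(u,U)$ is *safe* at $u$ if one of the following holds:

- $\tau\le\mu_F(u)$;
- $\tau=1$;
- $\tau$ is a power of two, and no mark lies strictly between $p(u)$ and $p(u)+2\tau$.

In each case, using (1) in the last one,
$$\text{if }b\text{ is ahead of }u\text{ and }1\le d_F(u,b)\le\tau,\text{ then }(u,b)\text{ is clear.}\tag{2}$$
Call $u$ *final* if $d_F(u,U)\le\mu_F(u)$. In that case every shortest $u$–$U$ path of $G$ avoids $F$, by Lemma 2.1(a).

**Definition 4.1 (Walk system).** A walk system has *states*. Each state has a *location* in $V$ and a number called its *range*. There are two operations, which may read $F$ and take $\tilde O(1)$ time.

- Step$(\alpha,\tau)$ is defined if $\tau\le n$ is a power of two, or if $\tau$ is at most the range of $\alpha$. It returns a list of states, each with the distance in $G$ from the location of $\alpha$ to its own location. It may also output vertices. It *succeeds* if it outputs a vertex of $U$ nearest to $o$ in $G-F$.
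- Lift$(\alpha,\beta)$ is defined for each state $\beta$ on that list, and returns a state.

For the analysis, some states located ahead of $o$ are declared *good*. Whenever $\alpha$ is a good state at $u$, $\tau$ is safe at $u$, and Step$(\alpha,\tau)$ is defined, we require two properties.

**(W1)** The call succeeds, or it returns a good state $\beta$ at a vertex $w$ ahead of $u$ with $d_F(u,w)\ge\tau$.

**(W2)** If this $\beta$ has $d_F(u,w)\le\mu_F(u)$, then Lift$(\alpha,\beta)$ is a good state located on $\pi(u,w)$, with range at least $4d(u,w)$.

**Algorithm 1.**
```
Expand(α)                                    // α is located at u
  for each power of two τ ≤ n and each β in Step(α,τ):
      generate β and Lift(α,β)
  Active ← ∅
  for k = ⌊log₂ n⌋ down to 0:
      Try ← {2^k} ∪ {τ, τ+2^k : τ ∈ Active};   Active ← ∅
      for each τ ∈ Try with τ ≤ range(α) and each β in Step(α,τ):
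          generate β, and let w be its location
          if τ ≤ d(u,w) < τ+2^k and μ̂_F(w) < γ·2^k:  add τ to Active
```

The procedure Walk$(\alpha_0)$ applies Expand to $\alpha_0$, and then recursively to all generated states, up to depth $h=6(2f+1)$. It *visits* $\alpha_0$ and all generated states.

**Lemma 4.2.** Walk takes $\tilde O(1)$ time from any state. If $\alpha_0$ is good, then some call of Step succeeds, or Walk$(\alpha_0)$ visits a good state at a final vertex.

*Proof.* A value made active at stage $k$ is a multiple of $2^k$. It lies within $(\gamma+1)2^k$ of $d(u,y)$ for some affected vertex $y$. So each stage has $O(\gamma)$ active values. Since $h$ is constant, the time bound follows.

Now suppose that no call succeeds and no visited good state is at a final vertex. Take a good state at position $p_0<d_F(o,U)$, and let $m$ be the least mark above $p_0$. We show that six levels of recursion reach a good state at position at least $m$. Repeating this at most $2f+1$ times reaches position $d_F(o,U)$. A vertex there is final, which is a contradiction.

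Write $x=m-p(u)$ for the current good state at $u$, and $x_0=m-p_0$. We stop as soon as $x\le0$. A *plain step* uses $\tau=1$ if $x=1$, and otherwise the largest power of two $\tau\le x/2$. It is safe, and $\tau>x/4$.

After three plain steps, $x<(3/4)^3x_0<x_0/2$. From then on, (1) gives $\mu_F(u)\ge x$.

Take a fourth plain step, from $u$ to $w$. If we have not stopped, then $x/4<d_F(u,w)<x\le\mu_F(u)$, and hence $d(u,w)=d_F(u,w)$. By (W2), Lift gives a good state between $u$ and $w$ with range greater than $x$. Make it the current state, and update $u$ and $x$. Now every $\tau\le x$ is safe and within range.

Let $\tau_k=2^k\lfloor x/2^k\rfloor$. For $k=\lfloor\log_2x\rfloor$ we have $\tau_k=2^k$, so Expand tries $\tau_k$ at stage $k$. Whenever $\tau_k$ is tried at stage $k$, (W1) gives a good state at some $w$ with $d_F(u,w)\ge\tau_k$. If $d_F(u,w)\ge x$ we stop, and this must happen when $k=0$.

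Otherwise $d(u,w)=d_F(u,w)\in[\tau_k,\tau_k+2^k)$ and $m-p(w)<2^k$. There are two cases.

- If $\mu_F(w)\ge2^k$, then $2^k$ is safe at $w$, because $w$ is not final. One more step reaches position at least $m$.
- If $\mu_F(w)<2^k$, then $\tau_k$ becomes active. So $\tau_{k-1}\in\{\tau_k,\tau_k+2^{k-1}\}$ is tried at the next stage of the same call of Expand.

In total we have used at most six levels. ∎

### 4.2 Constructing Win$(u,D,\Delta)$

Fix a nonempty set $U$. Let $D$ be a fault set, and let the *width* $\Delta\le n^{O(1)}$ be a power of two.

**Definition 4.3.** The triple $(u,D,\Delta)$ *fits* $F$ if some shortest $u$–$U$ path $P$ of $G-F$ avoids $D$ and has $|P|<d_D(u,U)+\Delta$.

For $w\in P$ we have $d_D(u,U)\le|P[u,w]|+d_D(w,U)$. Therefore,
$$\text{if }P\text{ shows that }(u,D,\Delta)\text{ fits and }w\in P,\text{ then }(w,D,\Delta)\text{ fits.}\tag{3}$$

**Lemma 4.4.** For every triple there is a structure Win$(u,D,\Delta)$ of size $\tilde O(\Delta)$ that, given $F$, outputs a list of stored vertices of $U$ in $\tilde O(1)$ time. If the triple fits $F$, the list contains a vertex of $U$ nearest to $u$ in $G-F$.

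The structure is a tree of depth $h$ whose nodes are labelled by triples. The root has the given triple. A node $(u,D,\Delta)$ stores a vertex of $U$ nearest to $u$ in $G$. If its depth is less than $h$ and $a=d_D(u,U)$ is finite, it has two kinds of children. With each child at a vertex $w$ we store $d(u,w)$.

1. **Region children.** For every power of two $\tau\le n$ and every $Z\in\mathcal Z(u,\tau)$, let $D_Z$ maximize $d_{D'}(u,U)$ among the fault sets $D'$ with no edge in $Z$. The value $\infty$ is allowed. Store $B(u,D_Z)$, and make a child $(w,D,\Delta)$ for every $w\in V(D_Z)$.

2. **Threshold children.** Put $D_0=D$. For $0<\ell<\Delta$, let $D_\ell$ maximize $\mu_{D'}(u)$ among the fault sets $D'$ with $d_{D'}(u,U)\ge a+\ell$. Such sets exist for an initial range of $\ell$, and we ignore the other values. Store $B(u,D_\ell)$ and $\mu_{D_\ell}(u)$ for each $\ell\ge 0$.

   For $\ell>0$, let $\mathrm{low}(\ell)$ be the largest power of two dividing $\ell$, and put $\ell^-=\ell-\mathrm{low}(\ell)$. Make a child
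   $$\big(w,\ D_{\ell^-},\ 2\,\mathrm{low}(\ell)\big)\qquad\text{for every }w\in V(D_\ell).$$

A node of width $\Delta$ takes $\tilde O(\Delta)$ space. Since $\sum_{0<\ell<\Delta}\mathrm{low}(\ell)=O(\Delta\log\Delta)$, the widths of its children also sum to $\tilde O(\Delta)$. The depth is constant, so the whole tree has size $\tilde O(\Delta)$.

### 4.3 Query Algorithm and Correctness

We run Walk from the root, with the root's vertex as the origin. The states are the nodes, and each has infinite range. Lift$(\alpha,\beta)$ returns $\alpha$. At a node with finite $a$, Step$(\alpha,\tau)$ does two things.

1. If $\tau\le n$ is a power of two, then for each $Z\in\mathcal Z(u,\tau)$ it outputs $B(u,D_Z)$ and returns the children made for $Z$.
2. It finds the largest $\ell^*>0$ with $\mu_{D_{\ell^*}}(u)\ge\tau$, and sets $\ell^*=0$ if there is none. Binary search works because $\mu_{D_\ell}(u)$ is nonincreasing for $\ell>0$. It outputs $B(u,D_{\ell^*})$ and returns the children made for the positive terms of the sequence $\ell^*,(\ell^*)^-,((\ell^*)^-)^-,\dots,0$.

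This takes $\tilde O(1)$ time. Every visited node also outputs its stored nearest vertex.

*Proof of Lemma 4.4.* Call a node good if its vertex is ahead of the origin and its triple fits $F$. The root is good by assumption, and (W2) is immediate. If $u$ is ahead of the origin, then any vertex of $U$ nearest to $u$ in $G-F$ is also nearest to the origin. In particular, a good node at a final vertex outputs a correct vertex. By Lemma 4.2, it remains to prove (W1).

Let $(u,D,\Delta)$ be good, as shown by a path $P$ ending at $z\in U$. Let $\tau$ be safe. At least one of the following cases applies.

*Case 1: $\tau$ is a power of two.* Let $b$ be the vertex of $P$ at distance $\tau$ from $u$. By (2) and Lemma 2.3, some $Z\in\mathcal Z(u,\tau)$ contains $\pi(u,b)$ and avoids $F$. So $F$ was a candidate for $D_Z$, and $d_{D_Z}(u,U)\ge|P|$.

If $P[b,z]$ contains an edge of $D_Z$, then by (3) the child at an endpoint of this edge is as required. Otherwise, $\pi(u,b)$ followed by $P[b,z]$ has length $|P|$ and avoids both $F$ and $D_Z$. It is shortest in both graphs, so the call succeeds by Lemma 2.5.

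*Case 2: $\tau\le\mu_F(u)$.* We have $a\le|P|<a+\Delta$. If $|P|>a$, then $F$ was a candidate for $D_{|P|-a}$. Hence in all cases $|P|\le a+\ell^*$. If $P$ avoids $D_{\ell^*}$, it is shortest in $G-D_{\ell^*}$, and the call succeeds by Lemma 2.5.

Otherwise, since $P$ avoids $D_0$, the sequence has a term $\ell>0$ such that $P$ uses an edge of $D_\ell$ but avoids $D_{\ell^-}$. Let $w$ be an endpoint of that edge. Then $d_F(u,w)\ge\mu_{D_\ell}(u)\ge\tau$.

The term $\ell$ is obtained from $\ell^*$ by clearing low-order bits, so $\ell^*<\ell+\mathrm{low}(\ell)$. Thus
$$|P|\le a+\ell^*<a+\ell^-+2\,\mathrm{low}(\ell)\le d_{D_{\ell^-}}(u,U)+2\,\mathrm{low}(\ell).$$
So $P$ shows that $(u,D_{\ell^-},2\,\mathrm{low}(\ell))$ fits. By (3), the child made for $\ell$ and $w$ is good. ∎

### 4.4 From finders to distances

**Lemma 4.5.** Suppose that every nonempty $U\subseteq V$ has a finder of size at most $N$, and that the finders share further tables of size $M$. Then there is an exact oracle for the sources $S$ with size $\tilde O(nN+M+\sigma n)$ and query time $\tilde O(1)$.

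*Proof.* **Construction.** Consider every vertex $v$, every $\tau$ that is at most $\rho(v)$ or is a power of two at most $n$, and every $Z\in\mathcal Z(v,\tau)$. Build a finder for the vertices of $Z$ at depth $\tau$, if there are any. By Lemmas 2.3 and 2.4, there are $\tilde O(n)$ finders.

For each vertex $w$ that this finder can output, store a highest-level vertex of $\pi(v,w)$ and its distance from $v$. Also store the *netpoints* of $\pi(v,w)$. These are its vertices at distances $0=j_0<j_1<\dots$ from $v$, ending at $\tau$, where
$$j_{i+1}-j_i=\max\big\{1,\ \lfloor\min(j_i,\tau-j_i)/\gamma\rfloor\big\}.$$
They cut the path into $\tilde O(1)$ segments. Finally, store $T_s$ with depths and preorder intervals for each $s\in S$.

**Testing a path.** A segment of length one passes the test if its edge is not in $F$. A segment of length $k\ge2$ starting at $x$ passes if $\hat\mu_F(x)\ge\gamma k$.

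If all segments pass, then $\pi(v,w)$ avoids $F$, by Lemma 2.1(a). Conversely, all segments pass if $(v,w)$ is clear. Indeed, the path then avoids $F$, and its vertex $x$ at distance $j$ from $v$ has $\mu_F(x)\ge\min(j,\tau-j)$.

**Query.** We walk backwards, with origin $t$ and target set $\{s\}$. A state is a pair $(v,c)$ with location $v$ and range $\rho(v)$. We start at $(t,0)$.

Step$((v,c),\tau)$ queries the finders of all $Z\in\mathcal Z(v,\tau)$ with $s$ and $F$. It returns $(w,c+\tau)$ for every listed $w$ whose segments all pass. It outputs nothing itself. Lift returns $(x,c+d(v,x))$, where $x$ is the stored highest-level vertex of $\pi(v,w)$.

The answer is the minimum of $c+d(v,s)$ over all visited states for which $\pi(s,v)$ avoids $F$. This condition is checked in $T_s$. The minimum of the empty set is $\infty$.

**Correctness.** Every visited state has $d_F(t,v)\le c$, so the answer is at least $d_F(s,t)$. Now assume that this distance is finite. Call $(v,c)$ good if $v$ is ahead of $t$ and $c=d_F(t,v)$.

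To prove (W1), let $\tau$ be safe, and let $b$ be ahead of $v$ with $d_F(v,b)=\tau$. By (2), some $Z\in\mathcal Z(v,\tau)$ contains $\pi(v,b)$ and avoids $F$. Its finder lists a vertex $w$ with $d_F(s,w)\le d_F(s,b)$. Since $Z$ avoids $F$, we have $d_F(v,w)=\tau$. So $w$ is also ahead of $v$. By (2), $(v,w)$ is clear, and the good state $(w,c+\tau)$ is returned.

Property (W2) follows from Lemma 2.4. By Lemma 4.2, we visit a good state at a final vertex, and that state contributes exactly $d_F(s,t)$. ∎

*Proof of Theorem 1.3.* Deleting $F$ splits a BFS tree into at most $f+1$ subtrees, each of diameter at most $2\,\mathrm{diam}(G)$. So every finite distance in $G-F$ is less than $(f+1)(2\,\mathrm{diam}(G)+1)$. Round this up to a power of two $\Delta$. The structures Win$(s,\emptyset,\Delta)$ for $s\in S$ form a finder of size $\tilde O(\sigma\Delta)$. Apply Lemma 4.5. ∎

## 5 Extending Our Approach to All Graphs

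Fix a nonempty set $U$. We build a finder of size $\tilde O(N)$, where $N=\sigma^{1/(f+1)}n^{f/(f+1)}$.

For an integer $\lambda\ge2$, take the sparse cover for radius $3\lambda$. The BFS tree argument just used gives an integer $\kappa=O(\log n)$, at least $3$ and independent of $\lambda$, such that for every cluster $C$ and fault set $F$,
$$\text{if }a,b\text{ are connected in }G[C]-F,\text{ then }d_F(a,b)\le\kappa\lambda.\tag{4}$$
Define the scales
$$L=1+\big\lceil(n/\sigma)^{1/(f+1)}\big\rceil,\qquad g_j=(8\kappa L)^j,\qquad\lambda_j=Lg_j\qquad(0\le j\le f).$$

### 5.1 Choosing a scale

Let $\delta_F$ denote distances in the multigraph obtained from $G-F$ by merging $U$ into one vertex, and let $\delta=\delta_\emptyset$. Then $\delta_F\le d_F$, and $\delta_F(a,U)=d_F(a,U)$.

**Definition 5.1.** A fault set $F$ is *regular at scale $j$* if, for all vertices $a$ and $b$,
$$\delta_F(a,b)\le2\kappa\lambda_j\quad\Longrightarrow\quad\delta_F(a,b)<\delta(a,b)+g_j.$$

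**Lemma 5.2.** Every fault set is regular at some scale $j\in\{0,\dots,f\}$.

*Proof.* Suppose that each scale $j$ has a violating pair $a_j,b_j$. In the merged graph, let $Q_j$ be a shortest path between them, and let $P_j$ be a shortest one that avoids $F$. Then $|Q_j|+g_j\le|P_j|\le2\kappa\lambda_j$.

View edge sets as vectors over $\mathrm{GF}(2)$. The $f+1$ vectors $Q_j\cap F$ are linearly dependent. So for some nonempty set $J$, the sum $\bigoplus_{j\in J}Q_j$ avoids $F$. Let $k=\max J$. The edge set
$$Q_k\oplus\bigoplus_{j\in J\setminus\{k\}}(Q_j\oplus P_j)$$
avoids $F$, and its only vertices of odd degree are $a_k$ and $b_k$. It therefore contains an $a_k$–$b_k$ path. But its size is at most
$$|Q_k|+\sum_{j<k}4\kappa\lambda_j=|Q_k|+\tfrac12\sum_{j<k}g_{j+1}<|Q_k|+g_k\le|P_k|.$$
This contradicts the choice of $P_k$. ∎

We build a separate structure for each scale and query all of them. From now on we fix a scale, write $g=g_j$ and $\lambda=\lambda_j$, and say simply *regular*. Let $\Delta$ be the least power of two greater than $fg$.

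### 5.2 Terminals and gates

Call the vertices of $A=\{v:\rho(v)\ge\lambda\}$ *terminals*. By Lemma 2.4, $|A|=\tilde O(n/\lambda)$, and
$$\text{any }\lambda\text{ consecutive vertices of a canonical path include a terminal.}\tag{5}$$

A maximizer can have its endpoints anywhere in the graph, and we cannot afford $n$ possible states. Part (a) of the next lemma replaces these endpoints by vertices from a small fixed set. Part (b) lets the walk advance when it is close to the faults.

**Lemma 5.3.** There are the following objects, none of which depends on $U$:

- a set $R\supseteq A\cup S$ of size $\tilde O(\sigma+n/\lambda)$;
- for each $r\in R$, a family $\mathcal Y(r)$ of $\tilde O(1)$ sets of terminals;
- a structure of size $\tilde O(n)$ that maps any fault set $F$ to a set $W(F)\subseteq R$ in $\tilde O(1)$ time.

They have two properties. Let $Q$ be a path of length at most $3\lambda$ from $r\in R$ to a terminal $b$.

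(a) If $r$ is a terminal and $Q$ has no vertex in $W(F)$, then $d_F(r,b)\le\kappa\lambda$.

(b) If $Q$ avoids $F$, then there are a vertex $r'\in W(F)\cup\{r\}$ on $Q$ and a set $Y\in\mathcal Y(r')$ such that $b\in Y$ and $d_F(r',y)\le\kappa\lambda$ for all $y\in Y$.

The proof uses the following splitting lemma, which we prove in Appendix A.

**Lemma 5.4.** Let $H$ be a connected graph with $k\ge2$ terminals. It has pairwise disjoint connected vertex sets, called *parts*, with these properties.

1. Each part has between $1$ and $2k/3$ terminals, and at most $f$ edges leave it.
2. For every fault set $F$, there is a component $K$ of $H-F$ such that every terminal outside $K$ lies in a part, and all but at most $2f$ parts are contained in $K$.

*Proof of Lemma 5.3.* **The hierarchy.** Every cluster that contains a terminal is the root of a tree of vertex sets. The children of a node $X$ with at least two terminals are the parts of $G[X]$. The depth is $O(\log n)$, so every vertex lies in $O(\log^2n)$ nodes. Every node contains a terminal, so there are $\tilde O(|A|)$ nodes.

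The *gates* of a non-root node are both endpoints of each edge that joins it to the rest of its parent. A node has at most $2f$ gates. Let $R$ consist of $A$, $S$ and all gates.

**The families.** In a node $X$, label each terminal by the index of the child containing it, or by $0$ if there is no such child. Prescribing at most $2f$ bits of the label selects a subset of $A\cap X$. Let $\mathcal Y(r)$ consist of all these subsets, over all nodes $X$ that contain $r$.

**Computing $W(F)$.** A node is *touched* if it contains an affected vertex. For a touched node $X$ with at least two terminals, let $K_X$ be the component of $G[X]-F$ given by Lemma 5.4. A child of $X$ is *damaged* if it is not contained in $K_X$. We list $\tilde O(1)$ nodes that include all damaged children, and let $W(F)$ be the set of their gates.

To do so, store a spanning tree of each $G[X]$, and mark one representative vertex in each child. For each touched $X$, first list its touched children. Next, $F$ splits the spanning tree into at most $f+1$ subtrees. For each subtree with at most $2f$ representatives, list the corresponding children. Each subtree is a union of $O(f)$ preorder intervals, so a sorted array of the representatives supports this in $\tilde O(1)$ time.

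An untouched damaged child is connected in $G[X]-F$, so it is disjoint from $K_X$. The subtree containing its representative is then also disjoint from $K_X$. All representatives in that subtree belong to damaged children, so there are at most $2f$ of them. Hence every damaged child is listed.

**An observation.** Let $Q'$ be a subpath of $Q$ that ends at $b$ and has at most one vertex in $W(F)$. It lies in some cluster. Let $X$ be the deepest node of that cluster's tree that contains $Q'$.

Suppose that $X$ is touched and has at least two terminals. Then $Q'$ meets no damaged child. Otherwise it would use an edge between that child and the rest of $X$, and both ends of that edge are in $W(F)$. Consequently, all terminals of $Q'$ lie in $K_X$.

**Proof of (a).** Assume $r\ne b$ and take $Q'=Q$. If $X$ is untouched, then $Q$ avoids $F$. Otherwise $r,b\in K_X$. In both cases (4) applies.

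**Proof of (b).** Let $r'$ be the last vertex of $Q$ in $W(F)\cup\{r\}$, and take $Q'=Q[r',b]$. This path connects $r'$ to $b$ in $G[X]-F$.

If $X$ is untouched or has only one terminal, take $Y=A\cap X$. Otherwise $b\in K_X$, and the label of $b$ differs from the indices of the at most $2f$ damaged children. Prescribe one bit of $b$'s label to exclude each of them. The resulting set $Y$ contains $b$ and lies in $K_X$.

In all cases, every vertex of $Y$ is connected to $r'$ in $G[X]-F$, and (4) applies. ∎

### 5.3 Constructing the finder

The states are the vertices $r\in R$. The range of $r$ is $\max\{\rho(r),\lambda\}$. For each state we store Win$(r,\emptyset,\Delta)$ and two kinds of maximizers.

1. **Long maximizers.** Consider each positive value $\tau'=\lambda\lfloor\tau/\lambda\rfloor$, where $\tau\le n$ is a power of two or $\tau$ is at most the range of $r$. For each $Z\in\mathcal Z(r,\tau')$, let $D(r,Z)$ maximize $d_D(r,U)$ among the regular fault sets $D$ with no edge in $Z$.

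2. **Short maximizers.** For each $Y\in\mathcal Y(r)$, let $D(r,Y)$ maximize $d_D(r,U)$ among the regular fault sets $D$ with $d_D(r,y)\le\kappa\lambda$ for all $y\in Y$.

The empty set is a candidate in both cases. With each maximizer $D$ of $r$, we store Win$(w,D,\Delta)$ and Win$(w,\emptyset,\Delta)$ for every $w\in V(D)\cup\{r\}$.

All finders share the structure of Lemma 5.3. They also share a table that gives, for all $r,w\in R$, the distance $d(r,w)$ and a highest-level vertex of $\pi(r,w)$.

**Lemma 5.5.** A finder has size $\tilde O(N)$, and the shared tables have size $\tilde O(nN)$.

*Proof.* A state $r$ has $\tilde O(1+\rho(r)/\lambda)$ maximizers. By Lemmas 2.4 and 5.3, there are $\tilde O(\sigma+n/\lambda)$ states and maximizers in total. Each costs $\tilde O(g)$ by Lemma 4.4. Since $\lambda=Lg$ and $g=\tilde O(L^f)$, each of the $f+1$ scales costs $\tilde O(\sigma L^f+n/L)=\tilde O(N)$.

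The shared tables take $\tilde O(n+|R|^2)$ space, and $|R|^2\le n|R|=\tilde O(n(\sigma+n/L))=\tilde O(nN)$. ∎

## 6 Query Algorithm

Given $s$ and $F$, the finder runs Walk from the state $s$ at each scale, with origin $s$ and target set $U$. It also queries Win$(r,\emptyset,\Delta)$ at every visited state $r$. Each Win structure is queried with $F$, and its list is added to the output.

**Algorithm 2.**
```
Probe(r,D)
  for each w in V(D) ∪ {r}:  query Win(w,D,Δ) and Win(w,∅,Δ)
  return W(D)

Step(r,τ)
  τ' ← λ⌊τ/λ⌋;   Mid ← {r};   Next ← ∅
  if τ' > 0:                                         // long move
      for each Z in 𝒵(r,τ'):  add Probe(r, D(r,Z)) to Mid
  for each r' in Mid ∪ W(F):                         // short move
      query Win(r',∅,Δ)
      for each Y in 𝒴(r'):  add Probe(r', D(r',Y)) to Next
  return Next
```

Lift$(r,w)$ returns $r$ if $4d(r,w)\le\lambda$. Otherwise it returns the stored highest-level vertex of $\pi(r,w)$. That vertex has level at least $4d(r,w)>\lambda$, so it is a terminal and hence a state.

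### 6.1 Running Time

The families $\mathcal Z(r,\tau')$ and $\mathcal Y(r')$ have $\tilde O(1)$ members. The query only runs through their stored maximizers, so the members themselves need not be stored. Computing $W(\cdot)$ and querying a Win structure each take $\tilde O(1)$ time. So Step and Lift take $\tilde O(1)$ time. By Lemma 4.2, so does the finder.

## 7 Correctness

Assume that $d_F(s,U)<\infty$, and fix a scale at which $F$ is regular (Lemma 5.2). Call a state good if it is ahead of $s$. By Lemma 4.4, a call succeeds whenever it queries a triple that fits $F$ and whose vertex is ahead of $s$.

Regularity of $F$, applied to $w$ and the merged vertex $U$, gives the following:
$$\text{if }d_F(w,U)\le3\lambda,\text{ then }(w,\emptyset,\Delta)\text{ fits }F.\tag{6}$$

The next lemma says that probing a maximizer either moves us forward or finds a window.

**Lemma 7.1.** Let $r$ be good, and let $P=\pi_F(r,z)$, where $z$ is a vertex of $U$ nearest to $r$ in $G-F$. Let $b$ be a terminal on $P$. Let $D$ be a stored maximizer of $r$ with $d_D(r,U)\ge|P|$. Assume that

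1. $P[r,b]$ avoids $D$, or
2. $|P[r,b]|\le3\lambda$ and $d_D(r,b)\le\kappa\lambda$.

Then Probe$(r,D)$ succeeds or returns a vertex of $P[b,z]$.

*Proof.* Suppose that $P[b,z]$ has no vertex in $W(D)$. We show that one of the queried triples, with its vertex on $P$, fits $F$.

If $P$ avoids $D$, then $(r,D,\Delta)$ fits. Otherwise consider the last edge of $D$ on $P$, and let $w$ be its endpoint nearer to $z$. Cut $P$ into pieces at $b$ and at every later terminal. By (5), each piece after $b$ has length at most $\lambda$.

If this last edge comes after the last terminal, then $(w,\emptyset,\Delta)$ fits by (6). So assume that it does not.

Every piece $P[a,a']$ that contains an edge of $D$ now has length at most $3\lambda$ and satisfies $d_D(a,a')\le\kappa\lambda$. For the first piece this is assumption 2. For the others it is Lemma 5.3(a), applied to $D$. Since $D$ is regular, each such piece has
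$$\delta_D(a,a')<|P[a,a']|+g.$$

In the last such piece, $P[w,a']$ avoids $D$. So $d_D(a,w)\le\kappa\lambda+3\lambda\le2\kappa\lambda$, and regularity also gives $\delta_D(a,w)<|P[a,w]|+g$.

At most $f$ pieces contain edges of $D$. Adding along $P$ gives $\delta_D(r,w)\le|P[r,w]|+fg$. Hence
$$|P|\le d_D(r,U)=\delta_D(r,U)\le|P[r,w]|+fg+d_D(w,U).$$
So $|P[w,z]|<d_D(w,U)+\Delta$. Since $P[w,z]$ avoids $D$, the triple $(w,D,\Delta)$ fits. ∎

**Lemma 7.2.** Step and Lift satisfy (W1) and (W2).

*Proof.* In (W2), the path $\pi(r,w)$ avoids $F$, so all its vertices are ahead of $r$. The state returned by Lift has range at least $4d(r,w)$ in both of its cases.

For (W1), let $r$ be good and $\tau$ safe, and suppose that the call does not succeed.

*The long move.* We claim that Mid contains a vertex $r_1$ ahead of $r$ with $d_F(r,r_1)\ge\tau-2\lambda$. If $\tau'=0$, take $r_1=r$.

Otherwise, let $P$ be the path of Lemma 7.1, and let $b'$ be its vertex at distance $\tau'$ from $r$. By (2), the pair $(r,b')$ is clear. So $P[r,b']=\pi(r,b')$, and some $Z\in\mathcal Z(r,\tau')$ contains this path and avoids $F$. Then $F$ was a candidate for $D=D(r,Z)$, so $d_D(r,U)\ge|P|$. Also, $P[r,b']$ avoids $D$.

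By (5), there is a terminal $b$ on $P[r,b']$ with $|P[r,b]|>\tau'-\lambda>\tau-2\lambda$. Lemma 7.1 with assumption 1 gives the vertex $r_1$.

*The short move.* Win$(r_1,\emptyset,\Delta)$ is queried without success, so (6) gives $d_F(r_1,U)>3\lambda$. Let $P_1$ be the canonical path in $G-F$ from $r_1$ to a nearest vertex of $U$. By (5), it has a terminal $b_1$ with $2\lambda\le|P_1[r_1,b_1]|\le3\lambda$.

Apply Lemma 5.3(b) to $P_1[r_1,b_1]$. It gives a vertex $r'\in W(F)\cup\{r_1\}$ on this subpath and a set $Y\in\mathcal Y(r')$ containing $b_1$, such that $F$ was a candidate for $D=D(r',Y)$. Therefore
$$d_D(r',U)\ge d_F(r',U)\qquad\text{and}\qquad d_D(r',b_1)\le\kappa\lambda.$$
Now apply Lemma 7.1 with assumption 2 to the suffix of $P_1$ that starts at $r'$. It shows that Next contains a vertex $w$ of $P_1$ at or after $b_1$. This vertex is ahead of $r$, and $d_F(r,w)\ge(\tau-2\lambda)+2\lambda=\tau$. ∎

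*Proof of Theorem 1.1.* By Lemmas 4.2 and 7.2, some step succeeds or we visit a good final state $r$. In the second case $d_F(r,U)=d(r,U)$, so the query to Win$(r,\emptyset,\Delta)$ succeeds. Thus our structure is a finder. Lemmas 4.5 and 5.5 give an exact oracle with query time $\tilde O(1)$ and size
$$\tilde O(nN)=\tilde O\big(\sigma^{1/(f+1)}n^{2-1/(f+1)}\big).$$

For the logarithmic factors, note that every walk has depth $O(f)$. In Win and in the finder, each level contributes a factor $\log^{O(f)}n$, for a total of $\log^{O(f^2)}n$. In the walk of Lemma 4.5, each level multiplies the query time by $\log^{O(f^2)}n$, for a total of $\log^{O(f^3)}n$.

Regularity can be checked in polynomial time, and each maximizer is found by trying all fault sets. So preprocessing is deterministic and takes $n^{O(f)}$ time. ∎

## 8 Conclusion and Open Problems

For any constant number of edge faults and any number of sources, we have determined the space needed for exact distances in undirected unweighted graphs, up to polylogarithmic factors. The same space suffices for polylogarithmic query time.

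Our proof does not cover vertex faults or directed graphs. The neighbours of one failed vertex can lie at many different distances from the source, so a constant number of marks no longer suffices. In a digraph, Lemma 2.1(b) and the parity argument both fail. Is there an oracle with the same bounds in these settings?

Two other questions remain. What is the right dependence on the largest weight when the weights are small integers? Can the exponent in the preprocessing time be made independent of $f$?

## Appendix A: Proof of Lemma 5.4

Write $\partial X$ for the set of edges of $H$ that leave $X$.

**Case 1: some set $X$ with $|\partial X|\le f$ has between $k/3$ and $2k/3$ terminals.** Take as parts the components of $H-\partial X$ that contain terminals. They cover all terminals, and there are at most $f+1\le2f$ of them. So any component $K$ works.

**Case 2: there is no such set.** Then for every fault set $F$, some component $K$ of $H-F$ has more than $2k/3$ terminals. Otherwise a union of components would satisfy Case 1.

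Call a connected set $X$ *light* if $|\partial X|\le f$ and it has at least one and fewer than $k/3$ terminals. Consider families of light sets that cover every terminal lying in some light set. Choose one that minimizes $\sum|\partial X|$ and, subject to that, $\sum|X|$. Its members are the parts.

The parts are disjoint. To see this, suppose that $X$ and $X'$ intersect. Counting edges gives
$$|\partial(X\setminus X')|+|\partial(X'\setminus X)|\le|\partial X|+|\partial X'|.$$
So we may assume $|\partial(X\setminus X')|\le|\partial X|$. Replace $X$ by those components of $H[X\setminus X']$ that contain terminals. The result is again a cover by light sets. The first sum does not increase and the second decreases, a contradiction.

Now fix $F$ and its large component $K$. Let $\mathcal L$ consist of the components of $H-K$ that contain terminals. They are light, and their boundaries have total size at most $|\partial K|\le f$. In particular, every terminal outside $K$ lies in a part.

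A part that meets both $K$ and its complement contains an edge of $\partial K$, so there are at most $f$ such parts. There are also at most $f$ parts disjoint from $K$. Indeed, each has a nonempty boundary, so if there were more, replacing them by $\mathcal L$ would decrease the first sum. This proves property 2.

The proof uses only that neither of the two replacements improves the family. So we can start with one light set for each coverable terminal and apply replacements until none is possible. This takes $n^{O(f)}$ time. ∎

## Appendix B: Proof of Theorem 1.2

Fix $k\ge1$. For $0\le j\le f$ we build a rooted tree $\mathcal T_j$ with $O(k^{j+1})$ vertices, of which $k^j$ are *special*. It has two properties.

- The depths of the special vertices are distinct consecutive integers.
- For each special vertex $x$, there is a set of at most $j$ edges whose deletion separates all shallower special vertices from the root, but does not separate $x$ from it.

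The tree $\mathcal T_0$ is one special vertex. For $\mathcal T_j$, take a path $v_k,\dots,v_1$ rooted at $v_k$. Join each $v_i$ to the root of its own copy of $\mathcal T_{j-1}$ by a path of length $i+(i-1)k^{j-1}$. The root of copy $i$ then has depth $k+(i-1)k^{j-1}$, which gives the first property. For the second, if $x$ is in copy $i$, delete $v_iv_{i-1}$ when $i>1$ and recurse in that copy.

Let $\mathcal T_f$ have at most $ck^{f+1}$ vertices, where $c$ depends only on $f$. For large $n$, put
$$\sigma'=\min\{\sigma,\lfloor n/(2c)\rfloor\},\qquad k=\big\lfloor(n/(2c\sigma'))^{1/(f+1)}\big\rfloor.$$
Take $\sigma'$ copies of $\mathcal T_f$ and make their roots sources. Choose any remaining sources arbitrarily. At least $n/2$ vertices lie outside the trees. Call them targets, and put an arbitrary bipartite graph between the special vertices and the targets.

Let $x$ be a special vertex in the tree of a source $s$, let $F$ be its deletion set, and let $t$ be a target. Any $s$–$t$ path in $G-F$ first leaves this tree at $x$ or at a deeper special vertex. So $d_F(s,t)=\mathrm{depth}(x)+1$ exactly when $xt$ is an edge.

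The oracle therefore determines the whole bipartite graph. This requires $\Omega(\sigma'k^fn)=\Omega(\sigma^{1/(f+1)}n^{2-1/(f+1)})$ bits in the worst case. ∎
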